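\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{defrem}[theorem]{Definition and Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\bB}{\mathbb B}
\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\oR}{\overline{\mathbb R}}
\newcommand{\ii}{\mathrm i}
\newcommand{\id}{\mathrm{id}}
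\newcommand{\Dinf}{\cD^{\mathrm{(inf\text{-}div)}}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}

\title[Limit theorems for unbounded tuples]{Infinite divisibility, stable laws and limit theorems for unbounded noncommuting variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Bercovici--Pata theory of free additive convolution is available for one unbounded variable and for several bounded ones. We establish it for several unbounded noncommuting variables, and thus for general $*$-distributions. The Boolean-to-free bijection extends to a homeomorphism onto the $\boxplus$-infinitely divisible distributions, and it matches the limits of all infinitesimal triangular arrays. In the tracial case we obtain a L\'evy--Hin\v cin parametrization by semifinite von Neumann algebras. We then classify the stable distributions and find their domains of attraction for $\alpha<2$. An $\alpha$-stable distribution corresponds to a tuple in the Haagerup $L^\alpha$-space of a von Neumann algebra, which may be of type III. Finally, we prove that whenever the normalized sums of free copies of an operator converge in $*$-distribution to a nonscalar limit, their Brown measures converge too.
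\end{abstract}

\maketitle

\section{Introduction}

On the set $\cP$ of Borel probability measures on $\bR$, free additive convolution $\boxplus$ has a complete limit theory. The limits of infinitesimal triangular arrays are the $\boxplus$-infinitely divisible measures \cite{BP00}, and these have a L\'evy--Hin\v cin representation \cite{BV}. A bijection $\bB$ from $\cP$ onto them, found by Bercovici and Pata, converts limit theorems for Boolean convolution $\uplus$ into limit theorems for $\boxplus$ \cite{BP99,CG,Wa}. No moments are assumed, so the theory covers stable laws and their domains of attraction.

Much less is known for several noncommuting variables, or for a single non-selfadjoint one. Belinschi and Nica \cite{BN} constructed $\bB$ on the space $\cD_c(k)$ of distributions of bounded $k$-tuples, and an operator-valued version appears in \cite{BPV}. Bercovici, Nica, Noyes and Szpojankowski \cite{BNNS} used the case $k=2$ to parametrize the bounded infinitely divisible $R$-diagonal $*$-distributions. All of this relies on moments. Unbounded operators have been treated in the tracial $R$-diagonal case \cite{KT,COR,Ka,KPZ}, where the questions reduce to questions about one symmetric measure on $\bR$. The purpose of this paper is to dispense with boundedness and with $R$-diagonality at the same time.

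We work in a space $\cD(k)$ which contains the joint distribution of every $k$-tuple of selfadjoint operators, bounded or not, with respect to a state which need not be a trace. One has $\cD(1)=\cP$, and $\cD_c(k)$ is dense in $\cD(k)$. Our first result (Theorem \ref{thm:main}) is that $\bB$ extends to a homeomorphism
\begin{equation}
\bB:\cD(k)\to\Dinf(k)
\end{equation}
onto the set of $\boxplus$-infinitely divisible distributions, and that for every infinitesimal array and all shifts $c_n\in\bR^k$,
\begin{equation}
\delta_{c_n}\uplus\mu_{n1}\uplus\cdots\uplus\mu_{nN_n}\to\lambda
\iff
\delta_{c_n}\boxplus\mu_{n1}\boxplus\cdots\boxplus\mu_{nN_n}\to\bB(\lambda).
\end{equation}
The theorem also gives an explicit criterion for convergence, and shows that no other limits occur.

For tracial distributions the parameters become more concrete. An infinitely divisible distribution is determined by a vector $\gamma\in\bR^k$, a real covariance matrix $V$, and a \emph{L\'evy measure}. The latter is a $k$-tuple $T$ of selfadjoint operators generating a semifinite von Neumann algebra $(\cN,\rho)$, with $\rho(T_i^2(1+T_i^2)^{-1})<\infty$ (Theorem \ref{thm:LH}).

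The stable distributions show a phenomenon that has no counterpart in one variable. A classical stable law on $\bR^k$ is described by a measure on the sphere. For $0<\alpha<2$ we find instead a bijection (Theorem \ref{thm:stable})
\begin{equation}\label{eq:introstable}
\left\{\begin{array}{c}\text{tracial $\alpha$-stable $\nu\in\cD(k)$,}\\ \text{up to translation}\end{array}\right\}
\leftrightarrow
\left\{\begin{array}{c}\text{generating selfadjoint $k$-tuples}\\ \text{in $L^\alpha(\cM)$, up to isomorphism}\end{array}\right\}.
\end{equation}
Here $\cM$ ranges over von Neumann algebras, and $L^\alpha(\cM)$ is Haagerup's space. Although $\nu$ is tracial, $\cM$ need not be semifinite. Every type III algebra with separable predual occurs for $k=3$. The factors generated by the non-tracial $\lambda$-circular elements, which are a basic example in \cite{BNNS}, occur already for $*$-distributions. Theorem \ref{thm:doa} describes the domains of attraction.

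For non-normal operators one also wants to follow the spectrum. This is a separate problem, because the Brown measure is not a continuous function of the $*$-distribution. We show (Corollary \ref{cor:brown}) that if $a_1,a_2,\dots$ are $*$-free copies of an arbitrary operator affiliated with a tracial $W^*$-probability space, $b_n\to\infty$, and $A$ is not a scalar, then
\begin{equation}
A_n:=\frac{a_1+\cdots+a_n}{b_n}-c_n\to A\ \text{in $*$-distribution}
\ \Longrightarrow\ \mathrm{Br}(A_n)\to\mathrm{Br}(A).
\end{equation}
Limit theorems of this kind were obtained for $R$-diagonal summands in \cite{COR}, where an explicit formula for the Brown measure is available. Our proof rests on a resolvent estimate with an absolute constant, valid for every sum of at least three identically distributed free operators (Proposition \ref{prop:two}).

Several of the tools have earlier sources. Inverting Cauchy transforms on cones is the method of \cite{BV}. Williams \cite{Wi} proved additivity of matrix-valued $R$-transforms for affiliated operators in the tracial setting. Conditionally positive functionals and their Fock space models come from \cite{GSS}. Noncommutative $L^p$-spaces were connected with analogues of stable variables by Junge \cite{Ju}, for the purpose of Banach space embeddings. The use of $2\times2$ subordination for Brown measures follows \cite{BSS}.

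Five sections follow. Section 2 sets up $\cD(k)$ and its transforms, and Section 3 contains the bijection and the limit theorem. The remaining sections are tracial. Section 4 gives the L\'evy--Hin\v cin parametrization, Section 5 treats stable distributions, and Section 6 treats Brown measures.

\section{The framework of $\cD(k)$ and its transforms}

\begin{defrem}\label{def:D}
(1) Let $\oR=\bR\cup\{\infty\}$ be the one-point compactification, and let $\cA$ be the full unital free product of $k$ copies of $C(\oR)$. The copy of $f\in C(\oR)$ in the $i$th factor is written $f(x_i)$. A state $\mu$ on $\cA$ has \emph{marginals} $\mu_1,\dots,\mu_k$, which are probability measures on $\oR$. We let $\cD(k)$ be the set of states with $\mu_i(\{\infty\})=0$ for all $i$, endowed with the weak$^*$ topology. Translations and dilations of $\bR^k$ act continuously on $\cD(k)$. Dilation by $t>0$ is denoted $D_t$.

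(2) A subset of $\cD(k)$ is \emph{tight} if its marginals form a tight set of measures on $\bR$. Convergent sequences are tight. Since the state space of $\cA$ is compact and metrizable, every tight sequence has a subsequence converging in $\cD(k)$.

(3) Any $k$ selfadjoint operators on a Hilbert space, together with a unit vector, define an element of $\cD(k)$. The bounded tuples give $\cD_c(k)$. In any representation of $\cA$, each $x_i$ has a spectral measure on $\oR$. Moving its part outside $[-m,m]$ to the point $m$ produces a bounded operator $X_i^{(m)}$, and $f(X_i^{(m)})\to f(x_i)$ strongly for $f\in C(\oR)$. Hence $\cD_c(k)$ is dense in $\cD(k)$. For the same reason, identities and norm estimates for matrices over $\cA$ can be checked on bounded tuples.

(4) If $\mu\in\cD(k)$ is a trace, the spectral projections at $\infty$ vanish in its GNS representation. So the tracial elements of $\cD(k)$ are exactly the distributions of selfadjoint tuples affiliated with tracial $W^*$-probability spaces. The \emph{$*$-distribution} of an affiliated operator $a$ is the distribution of $(\re a,\im a)$, as in \cite[Section 4]{BNNS}.
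\end{defrem}

\begin{notation}
(1) Consider the function
\[
q(x)=\frac{x}{\ii-x}=-\frac{x^2+\ii x}{1+x^2}.
\]
It satisfies $|1+2q|=1$, $q(-x)=\overline{q(x)}$ and $\re q=-|q|^2$. For $\ell\in\{\pm1,\dots,\pm k\}$ put $q_\ell=q(x_\ell)$, with the convention $x_{-i}=-x_i$. Thus $q_{-i}=q_i^*$.

Let $\cQ$ be the non-unital algebra generated by the $q_\ell$, and let $\cQ^2$ be the span of the products of two of its elements. Then $\bC1+\cQ$ is dense in $\cA$. Evaluated on tuples of small norm, each $p\in\cQ$ has a noncommutative Taylor series. We denote by $\partial_ip$ and $\partial_{ij}p$ the coefficients of $x_i$ and $x_ix_j$ in this series. The elements $q_1,\dots,q_k$ form a basis of $\cQ$ modulo $\cQ^2$, and $\partial_iq_j=-\ii\delta_{ij}$.

(2) For a word $w=(\ell_1,\dots,\ell_m)$ in the letters $\pm1,\dots,\pm k$, write
\[
x_w=\diag(x_{\ell_1},\dots,x_{\ell_m})=\sum_{i=1}^ke_i\otimes x_i,
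\qquad q_w=\diag(q_{\ell_1},\dots,q_{\ell_m}),
\]
where the $e_i$ are diagonal matrices with entries $0,\pm1$. For $a\in\bR^k$ put $a_w=\sum a_ie_i$. Each transform below is a family of functions, one for each $w$, of a variable $b\in M_m(\bC)$ with $\im b>0$. We suppress $w$ from the notation, and we apply functionals to matrices entrywise.

(3) We have $2(b+(b-\ii)q_w)=(b+\ii)+(b-\ii)(1+2q_w)$. This is invertible because $\|(b+\ii)^{-1}(b-\ii)\|<1$. Define analytic functions with values in $M_m(\cA)$ by
\[
\cR(b)=(1+q_w)\bigl(b+(b-\ii)q_w\bigr)^{-1},\qquad
Z(b)=\bigl(b+(b-\ii)q_w\bigr)^{-1}(b-\ii).
\]
On bounded tuples, $\cR(b)=(b-x_w)^{-1}$. Two applications of the resolvent identity give
\begin{equation}\label{eq:key}
b\cR(b)b-b=\ii\bigl(q_w-q_wZ(b)q_w\bigr).
\end{equation}

(4) A linear functional $\chi$ on $\cQ$ is \emph{admissible} if $|\chi(q_\ell Zq_{\ell'})|\le C\|Z\|$ for all $\ell,\ell'$ and all $Z\in\bC1+\cQ$. The functionals $Z\mapsto\chi(q_\ell Zq_{\ell'})$ then extend to $\cA$, and we set
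\[
\Lambda_\chi(b)=\ii\chi(q_w)-\ii\chi\bigl(q_wZ(b)q_w\bigr).
\]
\end{notation}

\begin{lemma}\label{lem:det}
An admissible functional $\chi$ is determined by $\Lambda_\chi$.
\end{lemma}

\begin{proof}
For $w=(\ell)$ we have $\Lambda_\chi(\ii)=\ii\chi(q_\ell)$. For $m\ge2$, let $E$ be the $m\times m$ matrix with ones on the superdiagonal and zeros elsewhere, and take $b=\ii-E/2$. Then $Z(b)=-\frac12\bigl(\ii-\frac12E(1+q_w)\bigr)^{-1}E$. On expanding the inverse, we see that the $(1,m)$ entry of $\Lambda_\chi(b)$ is a nonzero constant times
\[
\chi\bigl(q_{\ell_1}(1+q_{\ell_2})\cdots(1+q_{\ell_{m-1}})q_{\ell_m}\bigr).
\]
The elements on which $\chi$ has been evaluated span $\cQ$.
\end{proof}

\begin{remark}
The negative letters are essential. With positive letters alone, one only tests functions analytic in the lower half-plane. The Cauchy distribution is multiplicative on these, so a free pair and a classically independent pair of Cauchy variables would have the same transforms.
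\end{remark}

For $\mu\in\cD(k)$ put $G_\mu(b)=\mu(\cR(b))$. By \eqref{eq:key}, $\Lambda_\mu(b)=bG_\mu(b)b-b$.

\begin{lemma}\label{lem:K}
\emph{(1)} The matrix $G_\mu(b)$ is invertible, and $K_\mu(b):=b-G_\mu(b)^{-1}$ satisfies $\im K_\mu(b)\le0$. The functions $K_\mu$ determine $\mu$. If $\mu_n\to\mu$, then $K_{\mu_n}\to K_\mu$ locally uniformly.

\emph{(2)} Put $s(\mu)=\max_i|\mu(q_i)|$. As $s(\mu)\to0$ we have, locally uniformly in $b$,
\[
\Lambda_\mu(b)=O(s(\mu)),\qquad K_\mu(b)=\Lambda_\mu(b)+O(s(\mu)^2).
\]
\end{lemma}

\begin{proof}
(1) Work in the GNS representation, with cyclic vector $\Omega$. We have $\im\cR(b)=-\cR(b)^*(\im b)\cR(b)$. So $G_\mu(b)\zeta=0$ forces $\cR(b)(\zeta\otimes\Omega)=0$. Since also $\cR(b)=(b+q_w(b-\ii))^{-1}(1+q_w)$, and $1+q$ vanishes only at $\infty$, this forces $\zeta=0$.

The Schwarz inequality gives $\im G_\mu\le-G_\mu^*(\im b)G_\mu$, which means that $\im K_\mu\le0$. Lemma \ref{lem:det} shows that $K_\mu$ determines $\mu$. The last assertion holds because $\cR$ is norm continuous.

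(2) We have $\mu(q_\ell^*q_\ell)=-\re\mu(q_\ell)\le s(\mu)$. As $q_w$ is diagonal, the Cauchy--Schwarz inequality gives $\|\Lambda_\mu(b)\|\le(1+\|Z(b)\|)s(\mu)$. Finally, $K_\mu=\Lambda_\mu(1+b^{-1}\Lambda_\mu)^{-1}$.
\end{proof}

To define the Voiculescu transform, put
\[
\Gamma_M=\bigcup_{y\ge M}\{b:\|b-\ii y\|<y/8\},\qquad
\varepsilon_\mu(y)=\max_i\Bigl(\int\frac{x^2}{x^2+y^2}\,d\mu_i\Bigr)^{1/2}.
\]
The set $\Gamma_M$ is open and connected. As $y\to\infty$, the quantity $\varepsilon_\mu(y)$ decreases to $0$, uniformly on tight sets.

\begin{lemma}\label{lem:phi}
If $\varepsilon_\mu(M)\le1/100$, there is an analytic function $\phi_\mu$ on $\Gamma_M$ such that
\begin{equation}\label{eq:phi}
\phi_\mu(b)=K_\mu(b+\phi_\mu(b)),\qquad
\|\phi_\mu(b)\|\le4y\,\varepsilon_\mu(y)
\end{equation}
whenever $y\ge M$ and $\|b-\ii y\|<y/8$. The functions $\phi_\mu$ determine $\mu$. If $\mu_n\to\mu$, then $\phi_{\mu_n}\to\phi_\mu$ pointwise on $\Gamma_M$, for all large $M$.
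\end{lemma}

\begin{proof}
For $\|b-\ii y\|\le y/2$ we have
\[
b\cR(b)-1=x_w(\ii y-x_w)^{-1}\cdot\bigl(1+(b-\ii y)(\ii y-x_w)^{-1}\bigr)^{-1}.
\]
The first factor is diagonal and the second has norm at most $2$. Hence $\|bG_\mu(b)-1\|\le2\varepsilon_\mu(y)$. For $y\ge M$ this yields $\|K_\mu(b)\|\le4y\varepsilon_\mu(y)\le y/25$.

Now let $\|b-\ii y\|<y/8$. By Cauchy's estimate, $\omega\mapsto b+K_\mu(\omega)$ is a strict contraction of the ball $\|\omega-\ii y\|\le y/4$ into itself. Its fixed point $\omega(b)$ is analytic in $b$, and we set $\phi_\mu(b)=\omega(b)-b$. If $b$ also lies in the ball attached to $y'$, then $y'\le9y/7$. The fixed point attached to $y'$ is then within $y/8+y'/25<y/4$ of $\ii y$, so the two definitions agree.

We have $G_\mu(\omega(b))^{-1}=b$. Hence $\omega$ is an open map, and $\phi_\mu$ determines $G_\mu$ on an open set. By analyticity and Lemma \ref{lem:K}(1), it determines $\mu$. The last assertion follows from the uniform convergence of the contractions.
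\end{proof}

\section{The BBP bijection on $\cD(k)$ and limits of triangular arrays}

\begin{remark}\label{rem:known}
({\em Review of the two known cases.})

(1) Let $k=1$. The measures $\mu\in\cP$ correspond bijectively to the pairs $(\gamma,\sigma)$, with $\gamma\in\bR$ and $\sigma$ a finite positive measure on $\bR$, through
\[
K_\mu(z)=\phi_{\bB(\mu)}(z)=\gamma+\int\frac{1+xz}{z-x}\,d\sigma(x).
\]
The measures $\bB(\mu)$ are exactly the $\boxplus$-infinitely divisible ones, and the $n$th root of $\bB(\mu)$ has the pair $(\gamma/n,\sigma/n)$. Weak convergence of $\mu$, of $\bB(\mu)$, and of $(\gamma,\sigma)$ are equivalent. The operations $\boxplus$ and $\uplus$ are weakly continuous. See \cite{BV,SW,BP99}.

(2) Let $\mu\in\cD_c(k)$, and let $\kappa_n$ be its free cumulants. For $b\in\Gamma_M$ with $M$ large, $\phi_\mu(b)$ is the matrix-valued $R$-transform of \cite{Vo}, evaluated at $b^{-1}$:
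\begin{equation}\label{eq:series}
\phi_\mu(b)=\sum_{n\ge1}\sum_{i_1,\dots,i_n}\kappa_n(x_{i_1},\dots,x_{i_n})\,e_{i_1}b^{-1}e_{i_2}\cdots b^{-1}e_{i_n}.
\end{equation}
The same formula holds for $K_\mu$, with the coefficients of the $\eta$-series in place of the $\kappa_n$. By \cite{BN}, the set $\cD_c(k)$ is closed under $\boxplus$ and $\uplus$. Moreover, for each $\mu\in\cD_c(k)$ there is a $\boxplus$-infinitely divisible $\bB(\mu)\in\cD_c(k)$ whose $R$-transform is the $\eta$-series of $\mu$. Consequently
\begin{equation}\label{eq:ops}
\phi_{\mu\boxplus\mu'}=\phi_\mu+\phi_{\mu'},\qquad
K_{\mu\uplus\mu'}=K_\mu+K_{\mu'},\qquad
\phi_{\bB(\mu)}=K_\mu .
\end{equation}
By analytic continuation, these identities hold on every $\Gamma_M$ on which their terms are defined.
\end{remark}

\begin{proposition}\label{prop:ext}
The operations $\boxplus$, $\uplus$ and the map $\bB$ have unique continuous extensions to $\cD(k)$. The extensions satisfy \eqref{eq:ops} and commute with taking marginals. For free tuples affiliated with a tracial $W^*$-probability space, $\boxplus$ gives the distribution of the sum.
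\end{proposition}

\begin{proof}
Let $\mu_n\to\mu$ and $\mu_n'\to\mu'$, with $\mu_n,\mu_n'\in\cD_c(k)$. The marginals of $\mu_n\boxplus\mu_n'$ converge by Remark \ref{rem:known}(1), so this sequence is tight. By Lemma \ref{lem:phi}, any limit point has the transform $\phi_\mu+\phi_{\mu'}$. There is thus only one limit point, and it does not depend on the approximations. We call it $\mu\boxplus\mu'$. Its marginals are $\mu_i\boxplus\mu_i'$. The same argument, applied now to arbitrary convergent sequences in $\cD(k)$, proves continuity. The proofs for $\uplus$ and $\bB$ are identical, with Lemma \ref{lem:K} supplying the facts about $K$.

For the last assertion, truncate the two tuples. Their sums converge in measure, so the functions $q$ of these sums converge boundedly in $L^2$. The distributions therefore converge.
\end{proof}

We write $\Dinf(k)$ for the set of $\nu\in\cD(k)$ which have a $\boxplus$-root of every order. Note that $\delta_a\boxplus\mu$ is the translate of $\mu$ by $a\in\bR^k$.

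\begin{notation}\label{not:array}
Let $(\mu_{nr})_{1\le r\le N_n}$ be an array in $\cD(k)$. We assume that it is \emph{infinitesimal}, that is, $\max_r\mu_{nr,i}(\{|x|>\varepsilon\})\to0$ for all $i$ and all $\varepsilon>0$. Given $c_n\in\bR^k$, put
\[
\nu_n=\delta_{c_n}\boxplus\mu_{n1}\boxplus\cdots\boxplus\mu_{nN_n},\qquad
\lambda_n=\delta_{c_n}\uplus\mu_{n1}\uplus\cdots\uplus\mu_{nN_n}.
\]
Let $a_{nr}\in\bR^k$ have the coordinates $\int_{|x|<1}x\,d\mu_{nr,i}$, and let $\mu^\circ_{nr}$ be the translate of $\mu_{nr}$ by $-a_{nr}$. Define measures on $\bR$ and functionals on $\cQ$ by
\[
d\sigma_{n,i}=\sum_r\frac{x^2}{1+x^2}\,d\mu^\circ_{nr,i},\qquad
\psi_n(p)=\sum_r\mu_{nr}^\circ(p)+\sum_i\Bigl(c_n+\sum_ra_{nr}\Bigr)_i\partial_ip .
\]
Then $\psi_n(q_i)=-\sigma_{n,i}(\bR)-\ii\gamma_{n,i}$ for certain real numbers $\gamma_{n,i}$. By Cauchy--Schwarz, $\psi_n$ is admissible with constant $\max_i\sigma_{n,i}(\bR)$.

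The one-variable limit theorem \cite{BP00,CG,Wa} states that, for each $i$, the following are equivalent: the marginals $\nu_{n,i}$ converge; the marginals $\lambda_{n,i}$ converge; and
\begin{equation}\label{eq:onevar}
\gamma_{n,i}\text{ converges and }\sigma_{n,i}\text{ converges weakly.}
\end{equation}
Condition \eqref{eq:onevar} is also the criterion for convergence of the classical convolutions.
\end{notation}

\begin{theorem}\label{thm:main}
\emph{(1)} In the setting of Notation \emph{\ref{not:array}}, the following are equivalent.
\begin{enumerate}
\item[\rm(a)] The sequence $\nu_n$ converges to some $\nu\in\cD(k)$.
\item[\rm(b)] The sequence $\lambda_n$ converges to some $\lambda\in\cD(k)$.
\item[\rm(c)] The measures $\sigma_{n,i}$ are tight, and $\psi_n$ converges pointwise on $\cQ$ to some $\psi$.
\end{enumerate}
When these conditions hold, $\nu=\bB(\lambda)$ and $\phi_\nu=K_\lambda=\Lambda_\psi$.

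\emph{(2)} The map $\bB$ is a homeomorphism of $\cD(k)$ onto $\Dinf(k)$, and it carries $\uplus$ to $\boxplus$. The limits of infinitesimal arrays are exactly the elements of $\Dinf(k)$.
\end{theorem}

The estimates needed for the proof are collected in the next lemma.

\begin{lemma}\label{lem:asym}
Suppose that \eqref{eq:onevar} holds for every $i$. Then $K_{\lambda_n}-\Lambda_{\psi_n}\to0$ pointwise. For large $M$, we also have $\phi_{\nu_n}-K_{\lambda_n}\to0$ pointwise on $\Gamma_M$.
\end{lemma}

\begin{proof}
We start with a standard estimate. Let $\beta\in\cP$, let $a=\int_{|t|<1}t\,d\beta$, and suppose that $|a|\le1/2$. Then
\[
\Bigl|\int\frac{t-a}{1+(t-a)^2}\,d\beta\Bigr|\le C\int\frac{(t-a)^2}{1+(t-a)^2}\,d\beta ,
\]
with $C$ absolute. Indeed, on $\{|t|<1\}$ the left integrand differs from $t-a$ by at most a constant times the right integrand, and $\int_{|t|<1}(t-a)\,d\beta=a\beta(\{|t|\ge1\})$. On $\{|t|\ge1\}$ the right integrand is at least $1/5$.

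It follows that the numbers $s_{nr}=s(\mu_{nr}^\circ)$ satisfy $\sup_n\sum_rs_{nr}<\infty$. Infinitesimality gives $\max_rs_{nr}\to0$ and $\max_r|a_{nr}|\to0$. By Lemma \ref{lem:K}(2) and Cauchy's estimate, $K_{\mu_{nr}^\circ}$ and its derivative are $O(s_{nr})$ on compact sets. Since
\[
K_{\mu_{nr}}(b)=(a_{nr})_w+K_{\mu_{nr}^\circ}\bigl(b-(a_{nr})_w\bigr),
\]
the derivative of $K_{\mu_{nr}}$ is also $O(s_{nr})$, and
\[
K_{\mu_{nr}}(b)=(a_{nr})_w+\Lambda_{\mu_{nr}^\circ}(b)+O\bigl(s_{nr}(s_{nr}+|a_{nr}|)\bigr).
\]
Summing over $r$ and adding $(c_n)_w$ proves the first assertion.

The sequence $\nu_n$ is tight. So for large $M$ and $n$, the functions $\phi_{\nu_n}$ and $\phi_{\mu_{nr}}$ are all defined on $\Gamma_M$. Fix $b\in\Gamma_M$. By \eqref{eq:phi}, we have $\max_r\|\phi_{\mu_{nr}}(b)\|\to0$ and
\[
\phi_{\mu_{nr}}(b)-K_{\mu_{nr}}(b)
=K_{\mu_{nr}}\bigl(b+\phi_{\mu_{nr}}(b)\bigr)-K_{\mu_{nr}}(b)
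=O\bigl(s_{nr}\|\phi_{\mu_{nr}}(b)\|\bigr).
\]
Sum over $r$ and use \eqref{eq:ops}.
\end{proof}

\begin{proof}[Proof of Theorem \emph{\ref{thm:main}}]
(1) Each of (a) and (b) implies \eqref{eq:onevar}, by passage to the marginals. So does (c). Indeed, $\int f\,d\sigma_{n,i}=\psi_n(q_i^*f(x_i)q_i)$ converges for every polynomial $f$ in $q$ and $\bar q$, these polynomials are dense in $C(\oR)$, and the $\sigma_{n,i}$ are tight. We may therefore assume \eqref{eq:onevar}.

The sequences $\nu_n$, $\lambda_n$ and $\sigma_{n,i}$ are then tight. The $\psi_n$ are pointwise bounded and uniformly admissible, and $\cQ$ has countable dimension. So every subsequence has a further subsequence along which $\nu_n$, $\lambda_n$ and $\psi_n$ converge, say to $\nu$, $\lambda$ and $\psi$. Uniform admissibility gives $\Lambda_{\psi_n}\to\Lambda_\psi$ along this subsequence. By Lemma \ref{lem:asym}, $\phi_\nu=K_\lambda=\Lambda_\psi$, and hence $\nu=\bB(\lambda)$.

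By Lemmas \ref{lem:det}, \ref{lem:K} and \ref{lem:phi}, each of $\nu,\lambda,\psi$ determines the other two. Thus if one of the three sequences has a single limit point, so do the others.

(2) The formulas \eqref{eq:ops} show that $\bB$ is injective and carries $\uplus$ to $\boxplus$.

Let $\mu\in\cD(k)$, and choose $\mu_m\in\cD_c(k)$ with $\mu_m\to\mu$. For fixed $n$, the $n$th roots of the $\bB(\mu_m)$ have convergent marginals, by Remark \ref{rem:known}(1). Any limit point of these roots is an $n$th root of $\bB(\mu)$. Hence $\bB(\mu)\in\Dinf(k)$.

Conversely, let $\nu\in\Dinf(k)$. The marginals of its $n$th roots tend to $\delta_0$, so the roots form an infinitesimal array with $\nu_n=\nu$. By (1), $\nu$ is in the range of $\bB$. This also identifies the set of limits of arrays.

Finally, suppose that $\bB(\mu_m)\to\bB(\mu)$. Then $(\mu_m)$ is tight by Remark \ref{rem:known}(1). By continuity and injectivity, its only limit point is $\mu$.
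\end{proof}

\section{Parametrization of tracial infinitely divisible distributions}

\begin{definition}
A \emph{L\'evy measure} is a triple $(\cN,\rho,T)$ of the following kind. Here $\cN$ is a von Neumann algebra, possibly zero, and $\rho$ is a normal faithful semifinite trace on it. The tuple $T=(T_1,\dots,T_k)$ consists of selfadjoint operators affiliated with $\cN$ such that
\begin{enumerate}
\item[(i)] $\rho\bigl(T_i^2(1+T_i^2)^{-1}\bigr)<\infty$ for every $i$, and
\item[(ii)] the non-unital $*$-algebra generated by the $q(T_i)$ is weakly dense in $\cN$.
\end{enumerate}
Two L\'evy measures are identified if a trace-preserving isomorphism carries one tuple to the other. A \emph{L\'evy triple} consists of a vector $\gamma\in\bR^k$, a real symmetric positive semidefinite $k\times k$ matrix $V$, and a L\'evy measure.
\end{definition}

When $\cN$ is abelian, this is the usual notion of a L\'evy triple on $\bR^k$. To any L\'evy triple we attach the functional
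\begin{equation}\label{eq:psi}
\psi(p)=\sum_i\gamma_i\partial_ip+\sum_{i,j}V_{ij}\partial_{ij}p
+\rho\Bigl(p(T)-\sum_i\partial_ip\,\frac{T_i}{1+T_i^2}\Bigr),\qquad p\in\cQ.
\end{equation}
The argument of $\rho$ is integrable, because (i) says that $q(T_i)\in L^2(\cN,\rho)$. The functional $\psi$ is admissible, and it is characterized by $\psi(q_i-q_i^*)=-2\ii\gamma_i$ together with
\begin{equation}\label{eq:form}
\psi(p'^*p)=\rho\bigl(p'(T)^*p(T)\bigr)+\sum_{i,j}V_{ij}\,\overline{\partial_ip'}\,\partial_jp,\qquad p,p'\in\cQ.
\end{equation}
By \eqref{eq:key}, the function $\Lambda_\psi(b)$ is equal to the right-hand side of \eqref{eq:LH} below.

\begin{theorem}\label{thm:LH}
For $\nu\in\cD(k)$, the following are equivalent.
\begin{enumerate}
\item[\rm(a)] $\nu$ is the limit of a sequence $\nu_n$ built from an infinitesimal array of tracial distributions.
\item[\rm(b)] $\nu$ has a tracial $\boxplus$-root of every order.
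\item[\rm(c)] There is a L\'evy triple such that, for every word $w$,
\begin{multline}\label{eq:LH}
\phi_\nu(b)=\gamma_w+\sum_{i,j}V_{ij}\,e_ib^{-1}e_j\\
+(\id\otimes\rho)\Bigl(b(b-T_w)^{-1}b-b-\frac{T_w}{1+T_w^2}\Bigr).
\end{multline}
\end{enumerate}
The triple is uniquely determined by $\nu$, and every L\'evy triple occurs.
\end{theorem}

\begin{proof}
The implication (b) $\Rightarrow$ (a) is obtained from the array of roots.

Assume (a), and let $\psi$ be as in Theorem \ref{thm:main}. It is Hermitian, and on $\cQ^2$ it is a limit of positive traces on $\cA$. Let $\cK$ be the Hilbert space obtained from the form $\langle[p],[p']\rangle=\psi(p'^*p)$ on $\cQ$. Left multiplication defines a representation $\pi$ of $\cA$ on $\cK$. By the trace property, $J[p]=[p^*]$ defines an antiunitary involution.

Let $P$ be the projection onto the closure of $[\cQ^2]$. It commutes with $\pi$ and with $J$. The algebra $\pi(\cQ)$ annihilates $(1-P)\cK$, since $\langle\pi(p)\xi,[p']\rangle=\langle\xi,[p^*p']\rangle$. Therefore
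\[
[pp']=\pi(p)P[p']=J\pi(p'^*)JP[p].
\]
It follows that $P[p]\cdot P[p']=[pp']$ is a well-defined product on $P[\cQ]$. With the involution $J$, it makes $P[\cQ]$ a Hilbert algebra. By \cite[Part I, Chapters 5 and 6]{Di}, the weak closure $\cN$ of $\pi(\cQ)$ on $P\cK$ carries a normal faithful semifinite trace $\rho$ with
\[
\rho\bigl(\pi(p')^*\pi(p)\bigr)=\langle P[p],P[p']\rangle .
\]

Put $V_{ij}=\langle(1-P)[q_j],(1-P)[q_i]\rangle$. This matrix is positive semidefinite. It is symmetric, because $q_i^*\equiv-q_i$ modulo $\cQ^2$, so that $J(1-P)[q_i]=-(1-P)[q_i]$. Since $(1-P)[p]$ depends only on the numbers $\partial_ip$, we obtain \eqref{eq:form}, with $\pi(p)$ in place of $p(T)$. In particular, if $\sigma_i=\lim\sigma_{n,i}$, then
\[
\rho\bigl(\pi(q_i^*f(x_i)q_i)\bigr)+V_{ii}f(0)=\int_\bR f\,d\sigma_i,\qquad f\in C(\oR).
\]
The measure $\sigma_i$ does not charge $\infty$, and $|q(\infty)|=1$. So the spectral projection of $x_i$ at $\infty$ vanishes in $\cN$. Thus $\pi(q_i)=q(T_i)$ on $P\cK$, for a selfadjoint operator $T_i$. With $\gamma_i=-\im\psi(q_i)$, we have found a triple which satisfies \eqref{eq:psi}. This proves (c).

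Next we prove uniqueness. By Lemma \ref{lem:det}, $\nu$ determines the functional \eqref{eq:psi}, and hence $\gamma$, $\cK$ and $P$. By \eqref{eq:form}, the map $[p]\mapsto(p(T),V^{1/2}\partial p)$ embeds $\cK$ isometrically in $L^2(\cN,\rho)\oplus\bC^k$. The closure of $\{p(T):p\in\cQ^2\}$ in $L^2(\cN,\rho)$ is an $\cN$-bimodule. It therefore equals $zL^2(\cN,\rho)$ for a central projection $z$. As $1-z$ annihilates every $q(T_i)$, condition (ii) gives $z=1$. So $P$ is the projection onto the first summand, and the triple coincides with the one constructed above from $\psi$.

It remains to produce a tracial $\nu$ from an arbitrary triple. Dividing $\gamma$, $V$ and $\rho$ by $n$ will then give its $n$th root, and prove (c) $\Rightarrow$ (b). Condition (ii) is not needed for this.

If $T$ is bounded, the Fock space construction of \cite{GSS}, \cite[Lecture 13]{NS} over $\bC^k\oplus L^2(\cN,\rho)$ gives an element of $\cD_c(k)$ with the cumulants
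\begin{gather*}
\kappa_1(x_i)=\gamma_i+\rho\bigl(T_i^3(1+T_i^2)^{-1}\bigr),\qquad
\kappa_2(x_i,x_j)=V_{ij}+\rho(T_iT_j),\\
\kappa_n(x_{i_1},\dots,x_{i_n})=\rho(T_{i_1}\cdots T_{i_n}),\qquad n\ge3.
\end{gather*}
These are cyclically invariant, so the distribution is tracial. Summing \eqref{eq:series} gives \eqref{eq:LH}.

In general, apply this to $T_i^{(m)}=T_i1_{[-m,m]}(T_i)$, and call the result $\nu^{(m)}$. Let $\rho_i$ be the spectral distribution of $T_i$. The $i$th marginal of $\nu^{(m)}$ has the pair
\[
\Bigl(\gamma_i,\ V_{ii}\delta_0+\frac{x^2}{1+x^2}1_{[-m,m]}\,\rho_i\Bigr),
\]
so the sequence $\nu^{(m)}$ is tight. We have $q(T_i^{(m)})\to q(T_i)$ both in $L^2$ and $*$-strongly, so the right-hand sides of \eqref{eq:LH} converge. Any limit point of $\nu^{(m)}$ is the required distribution.
\end{proof}

\begin{remark}
Consider a bounded tracial infinitely divisible $R$-diagonal element $a$, as parametrized in \cite[Section 6]{BNNS}, and put $S=T_1+\ii T_2$. Then $\rho(S^{*2}S^2)=\kappa_4(a^*,a^*,a,a)=0$, so $S^2=0$. Thus the $R$-diagonal theory involves only L\'evy measures given by square-zero operators.
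\end{remark}

\section{Parametrization of stable distributions}

\begin{defrem}\label{def:stable}
Let $0<\alpha\le2$. A tracial $\nu\in\cD(k)$ is \emph{$\alpha$-stable} if $\nu^{\boxplus n}$ is a translate of $D_{n^{1/\alpha}}\nu$ for every $n$. Such a $\nu$ satisfies condition (b) of Theorem \ref{thm:LH}.

Suppose that $\mu$ is tracial, that $b_n\to\infty$, and that
\begin{equation}\label{eq:sums}
\nu_n=\delta_{c_n}\boxplus(D_{1/b_n}\mu)^{\boxplus n}\to\nu,
\end{equation}
where $\nu$ is not a point mass. Then some marginal of $\nu$ is not a point mass. The classical theory, applied to this marginal through \eqref{eq:onevar}, shows that $(b_n)$ is regularly varying with index $1/\alpha$, for some $\alpha\in(0,2]$. Now $\nu_n^{\boxplus m}$ is a translate of $D_{b_{mn}/b_n}\nu_{mn}$. Letting $n\to\infty$, we see that $\nu$ is $\alpha$-stable. So the stable distributions are exactly the limits of normalized sums.
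\end{defrem}

\begin{remark}\label{rem:Lp}
({\em Review of Haagerup's spaces.})
The \emph{core} of a von Neumann algebra $\cM$ is its crossed product $\widetilde\cM$ by a modular group. It carries the dual action $\theta$, whose fixed point algebra is $\cM$, and a canonical trace $\rho$ with $\rho\circ\theta_s=e^{-s}\rho$. The space $L^\alpha(\cM)$ consists of the $\rho$-measurable operators $T$ with $\theta_s(T)=e^{-s/\alpha}T$ for all $s$. For such $T$,
\begin{equation}\label{eq:tail}
\rho\bigl(1_{(t,\infty)}(|T|)\bigr)=\|T\|_\alpha^\alpha\,t^{-\alpha},\qquad t>0.
\end{equation}
Isomorphisms of von Neumann algebras correspond bijectively to isomorphisms of their cores which preserve $\theta$ and $\rho$.

Conversely, let $\theta$ be a continuous action of $\bR$ on a semifinite algebra $(\cN,\rho)$, with $\rho\circ\theta_s=e^{-s}\rho$. Then $(\cN,\theta,\rho)$ is the core of the fixed point algebra $\cN^\theta$. For these facts see \cite{Ha}, \cite[Chapter II]{Te} and \cite[Chapters X and XII]{Ta}.

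We call a selfadjoint tuple $T$ in $L^\alpha(\cM)$ \emph{generating} if the non-unital $*$-algebra generated by the $q(T_i)$ is weakly dense in $\widetilde\cM$.
\end{remark}

\begin{theorem}\label{thm:stable}
Let $0<\alpha<2$. A tracial distribution is $\alpha$-stable if and only if it has a L\'evy triple in which $V=0$ and the L\'evy measure is $(\widetilde\cM,\rho,T)$, for a von Neumann algebra $\cM$ and a generating tuple $T$ in $L^\alpha(\cM)$. Every such pair $(\cM,T)$ occurs. Two pairs give translates of the same distribution if and only if they are isomorphic.

The $2$-stable distributions are the translates of the distributions of semicircular families.
\end{theorem}

\begin{proof}
Formula \eqref{eq:LH} shows that $\nu^{\boxplus n}$ has the parameters $nV$ and $(\cN,n\rho,T)$. Since $\phi_{D_t\nu}(b)=t\phi_\nu(b/t)$, it also shows that $D_t\nu$ has the parameters $t^2V$ and $(\cN,\rho,tT)$. Translations change only $\gamma$. By uniqueness of the triple, $\nu$ is $\alpha$-stable if and only if the following hold for every $n$: first, $nV=n^{2/\alpha}V$; second, for $s=-\log n$ there is an automorphism $\theta_s$ of $\cN$ with
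\begin{equation}\label{eq:theta}
\theta_s(T_i)=e^{-s/\alpha}T_i\quad(1\le i\le k),\qquad\rho\circ\theta_s=e^{-s}\rho .
\end{equation}

Suppose that these conditions hold. The numbers $s$ for which such a $\theta_s$ exists form a dense subgroup of $\bR$. By the uniqueness argument in Theorem \ref{thm:LH}, this subgroup is the set of $s$ such that
\[
\rho\bigl(p(e^{-s/\alpha}T)\bigr)=e^{-s}\rho(p(T)),\qquad p\in\cQ^2 .
\]
The map $s\mapsto q(e^{-s/\alpha}T_i)$ is continuous in norm and in $L^2$. So the subgroup is closed, and it equals $\bR$.

Each $\theta_s$ is determined by \eqref{eq:theta}, so $\theta$ is an action. It is continuous, because it is implemented on $L^2(\cN,\rho)$ by the strongly continuous unitary group $p(T)\mapsto e^{s/2}p(e^{-s/\alpha}T)$. By Remark \ref{rem:Lp}, $\cN$ is the core of $\cM=\cN^\theta$. The $T_i$ are $\rho$-measurable by condition (i), so they belong to $L^\alpha(\cM)$.

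If $\alpha<2$, then $nV=n^{2/\alpha}V$ forces $V=0$. If $\alpha=2$, then \eqref{eq:tail} contradicts (i) unless $T=0$, and $\nu$ is a translated semicircular family. Such families are clearly $2$-stable.

Conversely, let $\alpha<2$ and let $T$ be a generating tuple in $L^\alpha(\cM)$. Then (i) follows from \eqref{eq:tail}, and the dual action satisfies \eqref{eq:theta}. So the distribution with this L\'evy measure and with $V=0$ is $\alpha$-stable.

Finally, an isomorphism between two such L\'evy measures intertwines the dual actions, by \eqref{eq:theta}. It therefore comes from an isomorphism of the algebras $\cM$.
\end{proof}

\begin{example}
Let $\varphi$ be a faithful normal state on $\cM$, with density $h\in L^1(\cM)$. Let $y_2,\dots,y_k\in\cM$ be selfadjoint elements whose orbits under the modular group of $\varphi$ generate $\cM$. Put
\[
T_1=h^{1/\alpha},\qquad T_j=h^{1/(2\alpha)}y_jh^{1/(2\alpha)}\quad(2\le j\le k).
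\]
The algebra generated by this tuple contains the unitaries $h^{\ii t}$. It also contains $ey_je$ for $e=1_{[1/r,r]}(h)$ and every $r>1$, and hence it contains $y_j$. The unitaries $h^{\ii t}$ implement the modular group, and together with $\cM$ they generate the core. So $T$ is generating.

(1) A properly infinite von Neumann algebra with separable predual is generated by two selfadjoint elements \cite{Wo}. Every such algebra therefore occurs in \eqref{eq:introstable} for $k=3$.

(2) Let $c$ be a $\lambda$-circular element, with $0<\lambda<1$. It generates a factor of type $\mathrm{III}_\lambda$, and the modular group multiplies $c$ by a nontrivial character of $\bR$ \cite{Sh}. The orbit of $y_2=c+c^*$ thus generates this factor. We obtain a tracial $\alpha$-stable $*$-distribution whose invariant $\cM$ is of type $\mathrm{III}_\lambda$.
\end{example}

The next theorem identifies the domains of attraction by a noncommutative form of regular variation.

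\begin{theorem}\label{thm:doa}
Let $\nu$ be $\alpha$-stable, with $\alpha<2$ and with generating tuple $T\ne0$. Let $\mu$ be the distribution of a tuple $X$ affiliated with a tracial $W^*$-probability space with trace $\tau$, and let $b_n\to\infty$. Then \eqref{eq:sums} holds for some $c_n\in\bR^k$ if and only if
\begin{equation}\label{eq:RV}
n\,\tau\bigl(f_1(X_{i_1}/b_n)\cdots f_m(X_{i_m}/b_n)\bigr)\to
\rho\bigl(f_1(T_{i_1})\cdots f_m(T_{i_m})\bigr)
\end{equation}
for all $m\ge1$, all $i_1,\dots,i_m$, and all $f_1,\dots,f_m\in C(\oR)$ vanishing near $0$.
\end{theorem}

\begin{proof}
Put $\mu_n=D_{1/b_n}\mu$, and let $a_n$ and $\mu_n^\circ$ be as in Notation \ref{not:array}. Under either hypothesis, $n\mu_{n,i}(\{|x|>\delta\})$ is bounded for each $\delta>0$. Also $a_n\to0$. So $f(x_i-a_{n,i})-f(x_i)$ tends to $0$ uniformly and in $L^1(n\mu_n)$, for each $f$ as in the statement. Consequently \eqref{eq:RV} is equivalent to the same statement for $n\mu_n^\circ$.

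Suppose that \eqref{eq:sums} holds. The product in \eqref{eq:RV} has the form $q_{i_1}^*Zq_{i_m}$, with $Z\in\cA$. Thus \eqref{eq:RV} follows from Theorem \ref{thm:main}(c), uniform admissibility, and \eqref{eq:form} with $V=0$.

Conversely, assume \eqref{eq:RV}. The case $m=1$ shows that the $\sigma_{n,i}$ have uniformly small tails. It also shows that $H(t)=\sum_i\mu_i(\{|x|>t\})$ satisfies $nH(tb_n)\to Ct^{-\alpha}$, with $C>0$. So $H$ is regularly varying with index $-\alpha$. Karamata's theorem \cite{BGT} gives
\[
\limsup_n\ n\int_{|x|\le\delta}x^2\,d\mu_{n,i}\le C'\delta^{2-\alpha}.
\]
For $\delta<1$ we have $|a_{n,i}|\le\bigl(\int_{|x|\le\delta}x^2\,d\mu_{n,i}\bigr)^{1/2}+\mu_{n,i}(\{|x|>\delta\})$. Hence $na_{n,i}^2\to0$, and the displayed bound holds for $\mu_n^\circ$ as well, with a different constant.

It follows that $q_\ell$ can be approximated in $L^2(n\mu_n^\circ)$, uniformly for large $n$, by uniformly bounded continuous functions of $x_\ell$ which vanish near $0$. The same functions approximate it in $L^2(\rho)$. By H\"older's inequality and \eqref{eq:RV}, $n\mu_n^\circ(p)\to\rho(p(T))$ for every $p\in\cQ^2$. Choose $c_n$ so that $\gamma_{n,i}=\gamma_i$. Then $\psi_n$ converges to the functional \eqref{eq:psi} of $\nu$, and Theorem \ref{thm:main} applies.
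\end{proof}

\section{Convergence of Brown measures}

All operators in this section are affiliated with tracial $W^*$-probability spaces.

\begin{remark}
({\em Review of Brown measures.})
If $\tau(\log^+|A|)<\infty$, the function $L_A(z)=\tau(\log|A-z|)$ is subharmonic, and $\mathrm{Br}(A)=\frac1{2\pi}\nabla^2L_A$ is a probability measure \cite{HS}. As $\eta\downarrow0$, the functions $L_{A,\eta}(z)=\frac12\tau(\log(\eta^2+|A-z|^2))$ decrease to $L_A$, and
\begin{equation}\label{eq:reg}
L_{A,\eta}(z)-L_A(z)=\int_0^\eta t\,\tau\bigl((t^2+|A-z|^2)^{-1}\bigr)\,dt .
\end{equation}
\end{remark}

\begin{theorem}\label{thm:brown}
Let $A_n$ be the sum of a scalar and $N_n\ge3$ identically $*$-distributed $*$-free operators. Suppose that $A_n\to A$ in $*$-distribution, and that the operators $\log^+|A_n|$ are uniformly integrable. Then $\mathrm{Br}(A_n)\to\mathrm{Br}(A)$ weakly.
\end{theorem}

The difficulty is to control \eqref{eq:reg} uniformly in $n$. For $z\in\bC$ and $\eta>0$, write
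\[
[z,\eta]=\begin{pmatrix}\ii\eta&z\\ \bar z&\ii\eta\end{pmatrix},\qquad
F_A(b)=\left((\id\otimes\tau)\left[\Bigl(b-\begin{pmatrix}0&A\\A^*&0\end{pmatrix}\Bigr)^{-1}\right]\right)^{-1}.
\]
As in Lemma \ref{lem:K}, we have $\im F_A(b)\ge\im b$. Put $y=z-A$ and $h=(\eta^2+y^*y)^{-1}$. Inverting the $2\times2$ matrix and using the trace property, we find that $F_A([z,\eta])=[W,\Theta]$, where $\Theta\ge\eta$ and
\begin{equation}\label{eq:F}
\eta\,\tau(h)=\frac{\Theta}{D^2},\qquad\tau(yh)=\frac{W}{D^2},\qquad D^2=\Theta^2+|W|^2 .
\end{equation}
We denote the positive number $D$ by $D_A(z,\eta)$.

\begin{proposition}\label{prop:two}
Let $A$ be a sum of $N\ge3$ $*$-free copies of an operator $a$. Then
\begin{equation}\label{eq:two}
|z-z'|\le7\bigl(D_A(z,\eta)+D_A(z',\eta')\bigr)
\end{equation}
for all $z,z'\in\bC$ and $\eta,\eta'>0$. Consequently there is a point $z_0\in\bC$ such that
\begin{equation}\label{eq:wegner}
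\eta\,\tau\bigl((\eta^2+|A-z|^2)^{-1}\bigr)\le\frac{21}{|z-z_0|},\qquad z\ne z_0,\ \eta>0 .
\end{equation}
\end{proposition}

\begin{proof}
Inequality \eqref{eq:two} passes to limits in measure, so in proving it we may assume that $a$ is bounded. We then have
\[
F_A(b)=F_a\bigl(\tfrac1Nb+(1-\tfrac1N)F_A(b)\bigr).
\]
Indeed, near $b=\ii t$ with $t$ large, this is the additivity of the $M_2(\bC)$-valued $R$-transform \cite{Vo}. Both sides are analytic on $\{\im b>0\}$.

Take $b=[z,\eta]$ and write $F_A(b)=[W,\Theta]$, $D=D_A(z,\eta)$. Then $[W,\Theta]=F_a([v,t])$, where
\[
v=\tfrac1Nz+(1-\tfrac1N)W,\qquad t=\tfrac1N\eta+(1-\tfrac1N)\Theta .
\]
Put $p=t/\Theta$, so that $1-1/N\le p\le1$. Put also $y=v-a$, $h=(t^2+y^*y)^{-1}$ and $\tilde h=(t^2+yy^*)^{-1}$. Applying \eqref{eq:F} to $a$, we get $\tau(h)=1/(pD^2)$ and $\tau(yh)=W/D^2$. Thus
\[
\zeta=(pD^2h)^{1/2},\qquad\tilde\zeta=(pD^2\tilde h)^{1/2}
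\]
are positive unit vectors in $L^2(\tau)$. Moreover,
\[
\langle y\zeta,\zeta\rangle=pW,\qquad
\|y\zeta\|_2^2=pD^2\bigl(1-t^2\tau(h)\bigr)=pD^2-p^2\Theta^2 .
\]
With $m=v-pW$, it follows that
\begin{equation}\label{eq:var}
(m-a)\zeta\perp\zeta,\qquad\|(m-a)\zeta\|_2^2=p(1-p)D^2\le D^2/N .
\end{equation}
The same computation gives \eqref{eq:var} with $(m-a)^*$ and $\tilde\zeta$ in place of $m-a$ and $\zeta$. Since $Nm=z-(\eta/\Theta)W$, we also have
\begin{equation}\label{eq:mean}
|Nm-z|\le D .
\end{equation}

Next we show that $\zeta$ and $\tilde\zeta$ are close to the vector $1$. By \eqref{eq:F} and Minkowski's inequality,
\[
\frac1D\le\bigl(\tau(th)^2+\tau(|y|h)^2\bigr)^{1/2}\le\tau\bigl((t^2+|y|^2)^{1/2}h\bigr)=\tau(h^{1/2}).
\]
Hence $\tau(\zeta)=\tau(\tilde\zeta)\ge\sqrt p$. So both vectors make an angle of at most $\beta$ with $1$, where $\cos^2\beta=1-1/N$.

Repeat the construction at $(z',\eta')$, and mark the resulting objects with a prime. The angle between $\zeta$ and $\tilde\zeta'$ is at most $2\beta$. Its cosine is therefore at least $1-2/N\ge1/3$, and its sine is at most $2/\sqrt N$. Now
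\[
(m-m')\langle\zeta,\tilde\zeta'\rangle
=\langle(m-a)\zeta,\tilde\zeta'\rangle-\langle\zeta,(m'-a)^*\tilde\zeta'\rangle .
\]
By the orthogonality and the norm bound in \eqref{eq:var}, the two terms on the right have modulus at most $2D/N$ and $2D'/N$. Thus $N|m-m'|\le6(D+D')$. Together with \eqref{eq:mean}, this proves \eqref{eq:two}.

Let $d(z)=\inf_\eta D_A(z,\eta)$. If $\inf d>0$, choose $z_0$ with $d(z_0)\le2\inf d$. Otherwise choose $z_n$ with $d(z_n)\to0$. This sequence is Cauchy by \eqref{eq:two}, and we let $z_0$ be its limit. In both cases $|z-z_0|\le21\,d(z)$ for all $z$. By \eqref{eq:F}, the left-hand side of \eqref{eq:wegner} is at most $1/D_A(z,\eta)$.
\end{proof}

\begin{proof}[Proof of Theorem \emph{\ref{thm:brown}}]
We first note that the distribution of $|A_n-z|$ converges weakly to that of $|A-z|$. Let $g$ be a real, compactly supported continuous function, equal to the identity on $[-M,M]$. The $*$-moments of $g(\re A_n)+\ii g(\im A_n)$ converge. This operator differs from $A_n$ by one whose support has small trace, uniformly in $n$, when $M$ is large. The distribution function of $|A_n-z|$ changes by no more than that trace, and the claim follows.

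By uniform integrability, $\tau(\log^+|A|)<\infty$, and $L_{A_n,\eta}\to L_{A,\eta}$ pointwise for each $\eta>0$. These functions are locally uniformly bounded, so they converge in $L^1_{\mathrm{loc}}$. By \eqref{eq:reg} and \eqref{eq:wegner}, for every disk $B$ of radius $R$,
\[
\|L_{A_n,\eta}-L_{A_n}\|_{L^1(B)}\le42\pi R\,\eta .
\]
Also $L_{A,\eta}\to L_A$ in $L^1_{\mathrm{loc}}$, by monotone convergence. Hence $L_{A_n}\to L_A$ in $L^1_{\mathrm{loc}}$. The Brown measures therefore converge as distributions. Since they and their limit are probability measures, they converge weakly.
\end{proof}

For normalized sums, the integrability hypothesis holds automatically.

\begin{corollary}\label{cor:brown}
Let $a_1,a_2,\dots$ be $*$-free copies of an operator $a$, and let $b_n\to\infty$ and $c_n\in\bC$. Suppose that $A_n=(a_1+\cdots+a_n)/b_n-c_n$ converges in $*$-distribution to a nonscalar operator $A$. Then the Brown measures of $A_n$ and $A$ are defined, and $\mathrm{Br}(A_n)\to\mathrm{Br}(A)$ weakly.
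\end{corollary}

\begin{proof}
Let $X$ be $\re a$ or $\im a$, and let $Y_n$ be the corresponding part of $A_n$. We write $\tau(|X|>t)$ for the trace of the spectral projection. It suffices to bound $\tau(|Y_n|>t)$ by a negative power of $t$, uniformly for large $n$. The letter $C$ denotes constants independent of $n$ and $t$.

By \eqref{eq:onevar}, the masses $\sigma_{n,i}(\bR)$ are bounded, so $n\tau(|X|>b_n)\le C$. By Definition and Remark \ref{def:stable}, $(b_n)$ is regularly varying with index $1/\alpha$. Potter's bound \cite{BGT} gives $b_{mn}\le Cm^{2/\alpha}b_n$ for all $m$ and all large $n$. Hence $n\tau(|X|>tb_n)\le Ct^{-\alpha/2}$ for $t\ge1$. In particular, $\tau(\log^+|a|)<\infty$.

Let $X_n$ be $X/b_n$, centered as in Notation \ref{not:array}. Splitting its distribution at $\sqrt t$, we obtain, for large $t$,
\[
\varepsilon_n(t):=n\,\tau\bigl(\min(1,X_n^2/t^2)\bigr)
\le n\,\tau\bigl(|X_n|>\sqrt t\bigr)+\frac{1+t}{t^2}\,\sigma_{n,i}(\bR)\le Ct^{-\alpha/4}.
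\]
Up to a scalar, $Y_n$ is a sum of $n$ free copies of $X_n$. Truncate each copy at level $t$. This changes the sum by an operator whose support has trace at most $n\tau(|X_n|>t)$. The truncated sum has variance at most $n\tau(X_n^21_{[-t,t]}(X_n))$. By Chebyshev's inequality, there is a number $m\in\bR$ with $\tau(|Y_n-m|>t)\le\varepsilon_n(t)$.

For large $t$ this bound is less than $1/2$, and the tightness of $(Y_n)$ forces $|m|\le2t$. Thus $\tau(|Y_n|>3t)\le Ct^{-\alpha/4}$, and Theorem \ref{thm:brown} applies.
\end{proof}

\begin{example}
Suppose that $\tau(a^*a)<\infty$, that $\tau(a)=0$, and that $\re a$ and $\im a$ are linearly independent. Approximating $a$ in $L^2$ by bounded operators, one sees from the free central limit theorem that $(a_1+\cdots+a_n)/\sqrt n$ converges in $*$-distribution to an elliptic element. The Brown measure of the latter is uniform on an ellipse \cite{BL}, which is a disk when $\tau(a^2)=0$. By Corollary \ref{cor:brown}, the Brown measures of the normalized sums converge to this elliptic law, whatever the Brown measure of $a$ may be.
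\end{example}

\end{document}
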